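\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage[colorlinks=true]{hyperref}
\calclayout

\swapnumbers
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{dfn}[lem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\colim}{colim}
\newcommand{\cc}{\mathcal}
\newcommand{\bb}{\mathbb}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Strict invariance in $\PP$-homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The homotopy sheaves of $\PP$-local Nisnevich sheaves of spaces over an arbitrary field are studied.
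It is proved that $\pi_1$ is strongly $\PP$-invariant, that the higher homotopy sheaves are strictly $\PP$-invariant,
and that every strongly $\PP$-invariant sheaf of Abelian groups is strictly $\PP$-invariant.
This solves a problem left open by Maity. Three consequences are derived:
(i) Postnikov towers of connected $\PP$-local spaces are $\PP$-local;
(ii) $\PP$-localization preserves $n$-connected spaces for all $n$;
(iii) the Hurewicz and Freudenthal theorems hold in $\PP$-homotopy theory.
The proofs use neither transfers nor homotopy purity, and the latter is shown to fail.
\end{abstract}

\maketitle
\thispagestyle{empty}\pagestyle{plain}
\tableofcontents

\section{Introduction}

Unstable motivic homotopy theory over a perfect field rests on two theorems of Morel~\cite{Mo}.
The first says that the fundamental sheaf of an $\bb A^1$-local space is strongly $\bb A^1$-invariant, that is,
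its $H^0$ and $H^1$ are homotopy invariant. The second says that a strongly $\bb A^1$-invariant sheaf of Abelian groups
is strictly $\bb A^1$-invariant, that is, all of its cohomology is homotopy invariant (see also~\cite{Ba}).
Together they allow one to argue by induction on the Postnikov tower, and they imply the unstable connectivity theorem
and the Hurewicz theorem. Morel's proof of the second theorem depends on homotopy purity~\cite{MV}
and on transfers for contracted sheaves.

Coherent cohomology is not $\bb A^1$-invariant, but it satisfies
   $$H^*(X,\cc O)\xrightarrow{\cong}H^*(\PP_X,\cc O).$$
This leads to the homotopy theory in which the projective line is contracted instead of the affine line.
Ayoub~\cite{Ay} introduced it for complexes of sheaves, proved a connectivity theorem in that setting
and applied it to an arithmetic Kodaira--Spencer class. The unstable theory was recently set up by Maity~\cite{Ma}.
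He showed that $\PP$-localization preserves connected spaces and that, over a perfect field,
the homotopy sheaves $\pi_n$, $n\geq1$, of a $\PP$-local space have $\PP$-invariant \emph{sections}.
The invariance of their \emph{cohomology}, and with it the existence of Postnikov towers, is left open in the introduction
of~\cite{Ma}. The difficulty pointed out there is that $\PP$ is not an interval and that no purity theorem is available.

The purpose of this paper is to solve this problem over every field. The main result, Theorem~\ref{main}, says that
for any pointed $\PP$-local space $\cc X$ the maps
   $$H^i(X,\pi_n\cc X)\longrightarrow H^i(\PP_X,\pi_n\cc X),\qquad X\in Sm/k,$$
are bijective for $n=1$, $i\leq 1$, and for $n\geq2$, $i\geq 0$. Its companion, Theorem~\ref{strict}, says that
for any sheaf of Abelian groups the $\PP$-invariance of $H^0$ and $H^1$ implies that of all $H^i$.

Both theorems are proved by induction on the dimension of the base. The induction alternates between two statements.
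Invariance over bases of dimension less than $d$ forces the cohomology of local schemes of dimension $d$ to vanish.
This is the effacement argument of Gabber and Colliot-Th\'el\`ene--Hoobler--Kahn~\cite{CHK}, in the non-Abelian form
familiar from~\cite{CO,Mo,Ma}. The return step is Proposition~\ref{key}. It says that the projective line over a
henselian local scheme of dimension $d$ behaves like a curve whose generic point has been replaced by a local scheme of
dimension $d$. Although this projective line has dimension $d+1$, its cohomology is therefore controlled by the vanishing
just obtained. The ingredients of Proposition~\ref{key}, Weierstrass preparation and Nisnevich patching, are standard
tools in the study of torsors (see~\cite{CO}).

Applications are given in Section~\ref{appl}. Theorem~\ref{postnikov} characterizes connected $\PP$-local spaces by their
homotopy sheaves, and Theorem~\ref{conn} is the unstable connectivity theorem in all degrees.
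The Hurewicz and Freudenthal theorems follow (Theorems~\ref{hurewicz} and~\ref{freud}).
In the final Section~\ref{concl} it is shown that homotopy purity in its usual form is false in $\PP$-homotopy theory.

\section{Preliminaries}

Let $k$ be any field and let $Sm/k$ be the category of smooth separated $k$-schemes of finite type.
A \emph{space} is a Nisnevich sheaf of $\infty$-groupoids on $Sm/k$, and all cohomology is Nisnevich cohomology
unless stated otherwise. We write $\pi_n\cc X$ for the homotopy sheaves of a pointed space $\cc X$, and
$\pi_n(\cc X(S))$ for the homotopy groups of its sections over $S$. A pointed space is \emph{$n$-connected} if
$\pi_j\cc X$ is trivial for $j\leq n$. For a sheaf of groups $G$, the symbols $H^i(-,G)$ and $K(G,i)$ with $i\geq2$
are used only when $G$ is Abelian. We put $BG=K(G,1)$.

A noetherian scheme $S$ is \emph{essentially smooth} if it is a cofiltered limit of schemes $S_\alpha\in Sm/k$ with
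affine \'etale transition maps. In this case we put $\cc X(S)=\colim\cc X(S_\alpha)$.
\emph{All local schemes below are assumed to be essentially smooth.} We shall use the following standard facts.

\begin{itemize}
\item[(N1)] A space takes elementary Nisnevich squares of essentially smooth schemes, and cofiltered limits of such squares,
to homotopy pullback squares. Its restriction to the small Nisnevich site of $S$ is a sheaf, and restriction commutes
with truncations. In particular, $\pi_j(K(G,i)(S))=H^{i-j}(S,G)$.

\item[(N2)] The Nisnevich topos of a noetherian scheme $S$ of dimension $d$ has homotopy dimension at most $d$
(see~\cite[\S3]{CM}). Thus a $(d-1)$-connected sheaf on $S$ has a section, and the space of sections of a $d$-connected sheaf
is connected. Postnikov towers converge, and equivalences are detected on henselian local schemes (see~\cite[\S7.2.1]{Lu}).
\end{itemize}

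We denote by $p:\PP_S\to S$ the projection and by $\infty:S\to\PP_S$ the section at infinity.

\begin{dfn}[\cite{Ay,Ma}]
A space $\cc X$ is \emph{$\PP$-local} if $p^*:\cc X(X)\to\cc X(\PP_X)$ is an equivalence for all $X\in Sm/k$.
The same then holds for all essentially smooth schemes. The localization functor onto $\PP$-local spaces is denoted by $L$.

A sheaf of groups $G$ is \emph{$\PP$-invariant} if it is $\PP$-local. It is \emph{strongly $\PP$-invariant}
if the presheaves $H^0(-,G)$ and $H^1(-,G)$ take each projection $\PP_X\to X$ to a bijection.
An Abelian sheaf $G$ is \emph{strictly $\PP$-invariant} if this holds for all $H^i(-,G)$.
\end{dfn}

\begin{ex}\label{examples}
(1) The sheaf $\cc O$ is strictly $\PP$-invariant, because its Nisnevich and Zariski cohomology agree.
It is not $\bb A^1$-invariant.

(2) The sheaf $\bb G_m$ is $\PP$-invariant and strictly $\bb A^1$-invariant. It is not strongly $\PP$-invariant,
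since $H^1(\PP_k,\bb G_m)=\bb Z$.
\end{ex}

Limits of $\PP$-local spaces are $\PP$-local; in particular, so are their loop spaces.
For a pointed space $\cc X$, let $\cc X_0\subset\cc X$ be the fibre of $\cc X\to\pi_0\cc X$ over the base point.

\begin{lem}\label{component}
If $\cc X$ is a pointed $\PP$-local space, then $\cc X_0$ is $\PP$-local.
\end{lem}

\begin{proof}
The space $\cc X_0(S)$ is a union of components of $\cc X(S)$. If $y\in\cc X_0(\PP_S)$, then $y\simeq p^*\infty^*y$
and $\infty^*y\in\cc X_0(S)$. So the equivalence $p^*$ matches the components of $\cc X_0(S)$ with those of $\cc X_0(\PP_S)$.
\end{proof}

\begin{lem}\label{sections}
Let $\cc Y$ be a pointed connected space and let $S$ be essentially smooth of finite dimension.
If $H^j(S,\pi_j\cc Y)$ is trivial for all $j\geq1$, then $\cc Y(S)$ is connected.
\end{lem}

\begin{proof}
The Postnikov tower gives exact sequences of pointed sets
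   $$H^j(S,\pi_j\cc Y)\to\pi_0(\tau_{\leq j}\cc Y(S))\to\pi_0(\tau_{\leq j-1}\cc Y(S)).$$
Hence every $\tau_{\leq j}\cc Y(S)$ is connected. For $j=\dim S$ the fibre of $\cc Y(S)\to\tau_{\leq j}\cc Y(S)$ is connected by~(N2).
\end{proof}

The geometric input is Gabber's presentation lemma. It is proved in~\cite[3.1.1]{CHK} for infinite fields
and in~\cite[1.1]{HK} for finite fields.

\begin{thm}[Gabber]\label{gabber}
Let $X\in Sm/k$ be affine and connected of dimension $m\geq1$, let $Z\subset X$ be a principal divisor and let $x\in Z$.
After replacing $X$ by an open neighborhood of $x$, there are an open subscheme $V\subset\bb A^{m-1}_k$
and an \'etale morphism $\varphi:X\to\bb A^1_V$ such that $Z$ is finite over $V$, the restriction $\varphi|_Z$
is a closed immersion, and $\varphi^{-1}(\varphi(Z))=Z$.
\end{thm}

The next statement is the usual effacement argument (cf.~\cite{CHK,CO,Ma}). We include the proof because we need to keep
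track of dimensions. A map of pointed sets has \emph{trivial kernel} if only the base point maps to the base point.

\begin{prop}\label{efface}
Let $\cc Y$ be a pointed space and let $d\geq0$. Suppose that
$\infty^*:\pi_0(\cc Y(\PP_S))\to\pi_0(\cc Y(S))$ has trivial kernel for every local scheme $S$ with $\dim S<d$.
Then $\pi_0(\cc Y(W))\to\pi_0(\cc Y(k(W)))$ has trivial kernel for every local scheme $W$ with $\dim W\leq d$.
\end{prop}

\begin{proof}
The scheme $W$ is a limit of spectra of local rings of smooth schemes, all of dimension $\dim W$.
So we may assume that $W=\spec\cc O_{X,x}$ with $X\in Sm/k$ affine and connected, and that $\dim W\geq1$.
After shrinking $X$, an element of the kernel is given by a section $y\in\cc Y(X)$ which is trivialized outside
a principal divisor $Z$ containing $x$.

Apply Theorem~\ref{gabber}, and let $S$ be the local scheme of $V$ at the image of $x$. Since $Z$ is finite over $V$,
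the point $\varphi(x)$ is closed in its fibre over $V$. Hence $\dim S=\dim W-1<d$.
Moreover, $\varphi(Z_S)$ is closed in $\PP_S$ and does not meet the section at infinity.
The maps $X_S\to\PP_S$ and $\PP_S\setminus\varphi(Z_S)\to\PP_S$ form an elementary Nisnevich square.
By~(N1) we can glue $y|_{X_S}$ to the base point over $\PP_S\setminus\varphi(Z_S)$.
This gives a section $y'\in\cc Y(\PP_S)$ with $\infty^*y'$ trivial. By assumption $y'$ is trivial, and hence so is its
pullback $y|_W$.
\end{proof}

\section{The projective line over a henselian base}

Throughout this section $U=\spec A$ is a henselian local scheme of dimension $d$, and $P=\PP_U$.
Since $P$ is proper over $U$, every closed point of $P$ lies in the closed fibre.
For such a point $z$ we put $Y_z=\spec\cc O^h_{P,z}$. The closed fibre of $Y_z\to U$ is the spectrum of a discrete
valuation ring, whose generic point is denoted by $\eta_z$. The local scheme of $Y_z$ at $\eta_z$ has dimension $d$.
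The same is true for the local scheme of $P$ at the generic point $\eta$ of the closed fibre.

We first recall a form of Weierstrass preparation.

\begin{lem}\label{weierstrass}
Let $f\in\cc O^h_{P,z}$ be a non-unit which does not vanish at $\eta_z$.
Then $V(f)\subset Y_z$ is finite over $U$ and maps isomorphically onto a closed subscheme $D\subset P$.
Moreover, $z$ is the only closed point of $D$, and $Y_z\times_PD=V(f)$.
\end{lem}

\begin{proof}
Choose a pointed \'etale neighborhood $(Y',y')$ of $z$, with trivial residue extension, on which $f$ is defined.
The zero scheme of $f$ in $Y'$ is quasi-finite over $U$ at $y'$. Since $A$ is henselian,
$C=\cc O_{Y',y'}/(f)$ is a finite $A$-algebra~\cite[Tag 04GG]{St}. So $C$ is henselian, and $\cc O^h_{P,z}/(f)=C^h=C$.

The local homomorphism $\cc O_{P,z}\to C$ is finite and satisfies $C/\mathfrak m_zC=k(z)$.
By Nakayama's lemma it is surjective; let $I$ be its kernel. The morphism $\spec C\to P$ is thus a finite monomorphism,
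hence a closed immersion. Its image $D$ is local with closed point $z$.
Finally, $\cc O^h_{P,z}/I\cc O^h_{P,z}=(\cc O_{P,z}/I)^h=C$, which proves the last assertion.
\end{proof}

The following proposition is the main tool of the paper.

\begin{prop}\label{key}
Let $q:\cc Y\to\cc Y'$ be a map of spaces and let $\alpha\in\cc Y'(P)$. For an essentially smooth scheme $T$
with a morphism to $P$, let $\cc F(T)$ be the homotopy fibre of $\cc Y(T)\to\cc Y'(T)$ over $\alpha|_T$. Suppose that:
\begin{itemize}
\item[$(1)$] $\cc F(Y_z)$ is non-empty for every closed point $z\in P$;
\item[$(2)$] $\cc F(W)$ is non-empty and connected for every local scheme $W$ over $P$ of dimension $d$.
\end{itemize}
Then $\alpha$ lifts to $\cc Y(P)$.
\end{prop}

\begin{proof}
The functor $\cc F$ satisfies Nisnevich excision and takes limits of schemes to filtered colimits.
By~(2), applied to the local scheme of $P$ at $\eta$, there are a closed subset $Z\subset P$ with $\eta\notin Z$ and a section
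$s\in\cc F(P\setminus Z)$. The set $Z$ meets the closed fibre in finitely many closed points $z_1,\ldots,z_r$.
Put $Y_i=Y_{z_i}$, and use~(1) to choose $s_i\in\cc F(Y_i)$.

Let $W_i$ be the local scheme of $Y_i$ at $\eta_{z_i}$. It maps to $P\setminus Z$, because its closed point maps to $\eta$.
By~(2) the restrictions of $s$ and $s_i$ to $W_i$ are homotopic. So there is $f_i\in\cc O(Y_i)$, not vanishing at $\eta_{z_i}$,
such that $Y_i\setminus V(f_i)$ maps to $P\setminus Z$ and
   \begin{equation}\label{homotopy}
    s|_{Y_i\setminus V(f_i)}\simeq s_i|_{Y_i\setminus V(f_i)}.
   \end{equation}
The element $f_i$ is not a unit, since $z_i\in Z$. Let $D_i\subset P$ be the closed subscheme attached to $f_i$
by Lemma~\ref{weierstrass}, and let $D$ be the union of the $D_i$.

The $D_i$ are pairwise disjoint, as their closed points are distinct. For $j\ne i$ the preimage of $D_j$ in $Y_i$ is closed
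and misses the closed point, so it is empty. We also have $Z\subset D$. Indeed, a point of $Z$ specializes to some $z_i$.
It therefore lifts to $Y_i$, and any lift lies in $V(f_i)$.

Thus $\bigsqcup Y_i\to P$ is an isomorphism over $D$. It is a limit of \'etale morphisms with the same property.
To see this, take a separated pointed \'etale neighborhood $Y'$ of $z_i$. The image of $V(f_i)\cong D_i$ is open and closed in
$Y'\times_PD$, and we may remove its complement from $Y'$. By~(N1) we obtain an equivalence
   $$\cc F(P)\simeq\cc F(P\setminus D)\times_{\prod_i\cc F(Y_i\setminus V(f_i))}\prod_i\cc F(Y_i).$$
The sections $s|_{P\setminus D}$ and $s_1,\ldots,s_r$, together with the homotopies~\eqref{homotopy},
define a point of the right hand side. This completes the proof.
\end{proof}

\section{Homotopy sheaves of $\PP$-local spaces}

The induction will be carried out with the help of the following notion.

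\begin{dfn}
Let $d\geq0$. A $\PP$-invariant sheaf of groups $G$ is \emph{acyclic below dimension $d$} if $H^i(\PP_U,G)$ is trivial
for every henselian local scheme $U$ with $\dim U<d$ and every $i\geq1$. Here only $i=1$ is considered if $G$ is not Abelian.
For $d=0$ the condition is empty.
\end{dfn}

\begin{prop}\label{step}
Let $G$ be a $\PP$-invariant sheaf of groups which is acyclic below dimension $d$. The following statements are true:
\begin{itemize}
\item[$(1)$] $p^*:K(G,i)(S)\to K(G,i)(\PP_S)$ is an equivalence for all $i\geq 1$ and all essentially smooth $S$ with $\dim S<d$;
\item[$(2)$] $H^i(W,G)$ is trivial for all $i\geq1$ and all local schemes $W$ with $\dim W\leq d$;
\item[$(3)$] if $G$ is Abelian, then $H^i(\PP_U,G)=0$ for all $i\geq2$ and all henselian local schemes $U$ of dimension $d$.
\end{itemize}
\end{prop}

\begin{proof}
(1). The map $K(G,i)(T)\to K(G,i)(\PP_T)$ is a map of sheaves on the small Nisnevich site of $S$.
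Its stalks are its values on henselian local schemes $U$ with $\dim U<d$. On such a scheme both sides have a single
non-trivial homotopy group, namely $G(U)=G(\PP_U)$ in degree $i$. So the map is an equivalence.

(2). By~(1), the space $K(G,i)$ satisfies the hypothesis of Proposition~\ref{efface}.
Hence $H^i(W,G)\to H^i(k(W),G)$ has trivial kernel. The target is trivial, because a field has no higher Nisnevich cohomology.

(3). Let $\alpha\in K(G,i)(\PP_U)$. We apply Proposition~\ref{key} to the base point $*\to K(G,i)$,
so that $\cc F(T)$ is the space of trivializations of $\alpha|_T$.
The space $\cc F(Y_z)$ is non-empty, since $Y_z$ is henselian.
If $W$ is local of dimension $d$, then $H^i(W,G)=0$ and $H^{i-1}(W,G)=0$ by~(2); here we use that $i\geq2$.
The first equality says that $\cc F(W)$ is non-empty, and the second that it is connected. Therefore $\alpha$ is trivial.
\end{proof}

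\begin{cor}\label{criterion}
For a sheaf of groups $G$ the following conditions are equivalent:
\begin{itemize}
\item[$(1)$] $G$ is strongly $\PP$-invariant;
\item[$(2)$] $G$ is $\PP$-invariant and acyclic below every dimension;
\item[$(3)$] $BG$ is $\PP$-local and, if $G$ is Abelian, so are all the spaces $K(G,i)$.
\end{itemize}
\end{cor}

\begin{proof}
$(1)\Rightarrow(2)$. For a henselian local scheme $U$, the set $H^1(\PP_U,G)=H^1(U,G)$ is trivial.
This settles the non-Abelian case. If $G$ is Abelian and acyclic below dimension $d$, then it is acyclic below
dimension $d+1$ by Proposition~\ref{step}(3), and we conclude by induction.

$(2)\Rightarrow(3)$. This is Proposition~\ref{step}(1).

$(3)\Rightarrow(1)$. Apply $\pi_1$ and $\pi_0$ to the equivalence $BG(X)\simeq BG(\PP_X)$.
\end{proof}

In particular, we have proved the following

\begin{thm}\label{strict}
Over any field, every strongly $\PP$-invariant sheaf of Abelian groups is strictly $\PP$-invariant.
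\end{thm}

We now turn to homotopy sheaves. For perfect fields the next lemma is due to Maity~\cite{Ma}.

\begin{lem}\label{invariant}
If $\cc X$ is a pointed $\PP$-local space and $n\geq1$, then $G=\pi_n\cc X$ is $\PP$-invariant.
\end{lem}

\begin{proof}
Proposition~\ref{efface}, applied to $\Omega^n\cc X$, shows that $G(U)\to G(k(U))$ is injective for every
henselian local scheme $U$. Hence $G(X)\to G(k(X))$ is injective for every connected $X\in Sm/k$.

Let $X$ be connected with function field $K$, and let $g\in G(\PP_X)$. We must show that $g=p^*\infty^*g$.
By the injectivity just proved, this can be checked on $\PP_K$. The fibre of $\Omega^n\cc X\to G$ over $g$
is a connected sheaf on the curve $\PP_K$, so it has a section by~(N2). Thus $g|_{\PP_K}$ lifts to
$\Omega^n\cc X(\PP_K)\simeq\Omega^n\cc X(K)$, and hence is pulled back from $K$.
\end{proof}

We can now prove the main theorem.

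\begin{thm}\label{main}
Let $k$ be any field and let $\cc X$ be a pointed $\PP$-local space.
Then $\pi_1\cc X$ is strongly $\PP$-invariant, and $\pi_n\cc X$ is strictly $\PP$-invariant for every $n\geq2$.
\end{thm}

\begin{proof}
Put $G_n=\pi_n\cc X$. These sheaves are $\PP$-invariant by Lemma~\ref{invariant}.
By Corollary~\ref{criterion} it is enough to show that they are acyclic below every dimension $d$.
We use induction on $d$, for all $n\geq1$ at once. The case $d=0$ is empty.

Suppose that all the $G_n$ are acyclic below dimension $d$. By Proposition~\ref{step}(2),
   \begin{equation}\label{vanish}
    H^i(W,G_m)\ \text{ is trivial for all }i,m\geq1\text{ and all local $W$ with }\dim W\leq d.
   \end{equation}
Fix $n\geq 1$ and a henselian local scheme $U$ of dimension $d$. In view of Proposition~\ref{step}(3),
it remains to show that every $G_n$-torsor $\alpha$ on $\PP_U$ is trivial.

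Consider $\cc Y=(\Omega^{n-1}\cc X)_0$. It is connected, and it is $\PP$-local by Lemma~\ref{component}.
Its first Postnikov truncation gives a fibre sequence
   \begin{equation}\label{cover}
    \wt{\cc Y}\longrightarrow\cc Y\xrightarrow{\ q\ }BG_n.
   \end{equation}
Here $\wt{\cc Y}$ is simply connected, and $\pi_j\wt{\cc Y}=G_{n-1+j}$ for $j\geq2$.

We apply Proposition~\ref{key} to $q$ and $\alpha$. If $\alpha$ is trivial over $T$, then $\cc F(T)\simeq\wt{\cc Y}(T)$,
which is non-empty. This holds for the henselian schemes $T=Y_z$, which gives the first hypothesis.
By~\eqref{vanish} it also holds for every local scheme $T=W$ of dimension $d$.
Moreover, $\wt{\cc Y}(W)$ is connected by~\eqref{vanish} and Lemma~\ref{sections}. This gives the second hypothesis.

Therefore $\alpha\simeq q(y)$ for some $y\in\cc Y(\PP_U)$. Since $\cc Y$ is $\PP$-local, we have $y\simeq p^*\infty^*y$.
So $\alpha$ is pulled back from the henselian scheme $U$, and hence it is trivial. This completes the induction.
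\end{proof}

\begin{cor}\label{zariski}
Let $\cc X$ be a pointed $\PP$-local space and let $n\geq1$. Then $\pi_n(\cc X(W))\cong(\pi_n\cc X)(W)$ for every
local scheme $W$, henselian or not. For $n\geq2$ the Zariski and Nisnevich cohomology groups of $\pi_n\cc X$ agree
on every $X\in Sm/k$.
\end{cor}

\begin{proof}
We now know~\eqref{vanish} for all $d$, which gives the second statement by the Leray spectral sequence.
By Lemma~\ref{sections}, applied to $\wt{\cc Y}$ and to $\Omega\wt{\cc Y}$, the space $\wt{\cc Y}(W)$ is simply connected.
The first statement follows by evaluating~\eqref{cover} at $W$.
\end{proof}

\section{Postnikov towers, connectivity and the Hurewicz theorem}\label{appl}

In this section we derive the basic theorems of unstable $\PP$-homotopy theory.
Once Theorems~\ref{strict} and~\ref{main} are available, the arguments are those used by Morel~\cite{Mo} for the affine line.

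\begin{thm}\label{postnikov}
For a pointed connected space $\cc X$ the following conditions are equivalent:
\begin{itemize}
\item[$(1)$] $\cc X$ is $\PP$-local;
\item[$(2)$] $\pi_n\cc X$ is strongly $\PP$-invariant for every $n\geq1$;
\item[$(3)$] $\tau_{\leq n}\cc X$ is $\PP$-local for every $n\geq1$.
\end{itemize}
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$. This is Theorem~\ref{main}.

$(2)\Rightarrow(3)$. We use induction on $n$, starting from $\tau_{\leq0}\cc X=*$. Let $U$ be a henselian local scheme.
Evaluate the fibre sequence
   $$K(\pi_n\cc X,n)\to\tau_{\leq n}\cc X\to\tau_{\leq n-1}\cc X$$
at $U$ and at $\PP_U$. The map $p^*$ is an equivalence on the bases by induction, and on the fibres by Corollary~\ref{criterion}.
The bases are connected, because $U$ is henselian. So $p^*$ is an equivalence on the total spaces.
By~(N2) the space $\tau_{\leq n}\cc X$ is $\PP$-local.

$(3)\Rightarrow(1)$. The space $\cc X$ is the limit of its Postnikov tower.
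\end{proof}

The case $n=0$ of the next theorem is proved in~\cite{Ma}.

\begin{thm}\label{conn}
Let $n\geq0$. The following statements are true:
\begin{itemize}
\item[$(1)$] if a pointed space $\cc X$ is $n$-connected, then so is $L\cc X$;
\item[$(2)$] if a map $\cc X\to\cc X'$ of pointed connected spaces is an isomorphism on $\pi_j$ for $j\leq n$,
then so is $L\cc X\to L\cc X'$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\cc X$ be connected. Then $\cc X\to L\cc X$ factors through $(L\cc X)_0$, which is $\PP$-local by Lemma~\ref{component}.
Hence the identity of $L\cc X$ factors through $(L\cc X)_0$, and $L\cc X$ is connected.

By Theorem~\ref{postnikov} the space $\tau_{\leq n}L\cc X$ is $\PP$-local. It is therefore initial among
the $n$-truncated $\PP$-local spaces under $\cc X$, and so it depends only on $\tau_{\leq n}\cc X$.
This proves~(2). Statement~(1) is the case $\cc X'=*$.
\end{proof}

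For a pointed space $\cc X$, let $\wt{\bb Z}(\cc X)$ be its reduced chain complex in the derived category of
Nisnevich sheaves of Abelian groups. Following~\cite{Ay}, denote by $\wt H_j^{\PP}(\cc X)$ the homology sheaves
of the $\PP$-localization of this complex.

\begin{thm}\label{hurewicz}
Let $\cc X$ be a pointed $(n-1)$-connected space, $n\geq1$. The following statements are true:
\begin{itemize}
\item[$(1)$] $\pi_n\cc X\to\pi_nL\cc X$ is the universal homomorphism to a strongly $\PP$-invariant sheaf of groups
(of Abelian groups if $n\geq2$);
\item[$(2)$] the Hurewicz map $\pi_nL\cc X\to\wt H_n^{\PP}(\cc X)$ is an isomorphism if $n\geq2$.
For $n=1$ it is an isomorphism if and only if $\pi_1L\cc X$ is Abelian.
\end{itemize}
\end{thm}

\begin{proof}
(1). The sheaf $\pi_nL\cc X$ is strongly $\PP$-invariant by Theorem~\ref{main}. Let $G$ be a sheaf as in the statement.
Then $K(G,n)$ is $\PP$-local by Corollary~\ref{criterion}. Both $\cc X$ and $L\cc X$ are $(n-1)$-connected, by Theorem~\ref{conn}.
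In terms of pointed homotopy classes we get
   $$\Hom(\pi_nL\cc X,G)=[L\cc X,K(G,n)]=[\cc X,K(G,n)]=\Hom(\pi_n\cc X,G).$$

(2). Let $C$ be the $\PP$-localization of $\wt{\bb Z}(\cc X)$. Each homology sheaf of $C$ is $\pi_2$ of the $\PP$-local space
underlying a shift of $C$, so it is strictly $\PP$-invariant. By the hypercohomology spectral sequence,
the truncation $\tau_{<n}C$ is $\PP$-local. The map $\wt{\bb Z}(\cc X)\to\tau_{<n}C$ is zero, since its source has no homology
in degrees less than $n$. Hence $C\to\tau_{<n}C$ is zero, and $\tau_{<n}C=0$. (This recovers the connectivity theorem of~\cite{Ay}.)
For a strictly $\PP$-invariant sheaf $M$ we obtain
   $$\Hom(\wt H_n^{\PP}(\cc X),M)=\Hom(C,M[n])=[\cc X,K(M,n)]=\Hom(\pi_nL\cc X,M).$$
If $\pi_nL\cc X$ is Abelian, it is strictly $\PP$-invariant by Theorem~\ref{strict}, and the claim follows from Yoneda's lemma.
The converse for $n=1$ is clear.
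\end{proof}

\begin{thm}\label{freud}
The following statements are true:
\begin{itemize}
\item[$(1)$] if $\cc X$ is a pointed simply connected space, then $L\Omega\cc X\simeq\Omega L\cc X$;
\item[$(2)$] if $\cc X$ is a pointed $(n-1)$-connected space, $n\geq1$, then the suspension map
$\pi_jL\cc X\to\pi_{j+1}L\Sigma\cc X$ is an isomorphism for $j\leq2n-2$.
\end{itemize}
\end{thm}

\begin{proof}
(1). If $\cc Z$ is $\PP$-local, then so is the internal mapping space from any space to $\cc Z$.
Hence $L$ preserves finite products. So $\cc G=L\Omega\cc X$ is a group object, and it is connected by Theorem~\ref{conn}.
The map $\cc X=B\Omega\cc X\to B\cc G$ becomes an equivalence after applying $L$, as this is true in each degree
of the bar construction. The space $B\cc G$ is simply connected, and its higher homotopy sheaves are the sheaves
$\pi_j\cc G$, $j\geq1$. By Theorems~\ref{main} and~\ref{postnikov} it is $\PP$-local. Thus $L\cc X\simeq B\cc G$, as required.

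(2). The classical Freudenthal theorem, applied to stalks, shows that $\cc X\to\Omega\Sigma\cc X$ is an isomorphism on
$\pi_j$ for $j\leq2n-2$. Now apply Theorem~\ref{conn}(2), and apply~(1) to the simply connected space $\Sigma\cc X$.
\end{proof}

\section{Concluding remarks}\label{concl}

For a smooth closed subscheme $Z\subset X$ with normal bundle $N$, homotopy purity~\cite{MV} identifies
$X/(X\setminus Z)$ with the Thom space $N/(N\setminus Z)$ after $\bb A^1$-localization.
It is remarked in~\cite{Ma} that the correct form of purity for $\PP$-local spaces is unclear.
The following statement shows that the usual form is false, even in the non-canonical sense.
So the results above could not have been obtained by first establishing it.

\begin{prop}
There are a smooth projective complex surface $X$ and a smooth curve $Z\subset X$ with normal bundle $N$ such that
the pointed spaces $L(X/(X\setminus Z))$ and $L(N/(N\setminus Z))$ are not equivalent.
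\end{prop}

\begin{proof}
We use Serre's example~\cite[VI, 3.2]{Ha}. Let $E$ be an elliptic curve and let $X$ be the ruled surface over $E$
associated with the non-split extension of $\cc O_E$ by $\cc O_E$. It has a section $Z$ with trivial normal bundle such that
every regular function on $X\setminus Z$ is constant. Hence $H^1_Z(X,\cc O)$ embeds in the one-dimensional space $H^1(X,\cc O)$.
On the other hand, $N=E\times\bb A^1$, so $H^1_Z(N,\cc O)$ contains the infinite-dimensional space $\bb C[t,t^{-1}]/\bb C[t]$.

The space $K(\cc O,1)$ is $\PP$-local by Example~\ref{examples}(1). The two vector spaces above are therefore
the sets of pointed homotopy classes of maps from $L(X/(X\setminus Z))$ and from $L(N/(N\setminus Z))$ to $K(\cc O,1)$,
with the linear structure induced by the target. As their dimensions differ, the two spaces are not equivalent.
\end{proof}

Our results concern the sheaves $\pi_n$ with $n\geq1$. The proof of Proposition~\ref{efface} glues a section to a base point
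defined over $k$, and so it gives no control over the other components of a space. Maity~\cite{Ma} proves, over a perfect field, that
$\pi_0$ of a $\PP$-local $H$-group is $\PP$-invariant. We do not know whether this holds for an arbitrary $\PP$-local space.

\end{document}
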